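# Chaotic geodesics and the sharp loss of derivatives for Grushin wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal L=-\Delta_x-V(x)\Delta_y$ on $\mathbb R^{d_1}\times\mathbb R^{d_2}$, where $V$ is a homogeneous polynomial that is positive off the origin, and let $d=d_1+d_2$. We prove that the wave propagator of $\mathcal L$ loses at most $d|1/p-1/2|$ derivatives in $L^p$. If $d_1\ge2$, this loss is attained for all $p$ by convex potentials of every sufficiently large even degree. For $d_1=2$ it is attained generically in an open set of potentials. For these operators the wave propagator is as singular as an arbitrary spectral multiplier of the same smoothness. The proof bounds the loss from below in terms of the Hausdorff dimension of horseshoes of the Hamiltonian $|\xi|^2+V(x)$.

## 1. Introduction

### 1.1. Setting and main result

Let $\mathcal L$ be a nonnegative self-adjoint second-order differential operator on a manifold of dimension $d$. Two exponents describe its functional calculus on $L^p$. The *wave exponent* is
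$$\alpha_p(\mathcal L)=\inf\{\alpha\ge0:\ (1+\mathcal L)^{-\alpha/2}e^{i\sqrt{\mathcal L}}\text{ is bounded on }L^p\}.$$
The *multiplier threshold* $\varsigma(\mathcal L)$ is the infimum of the $s$ such that $\sup_{t>0}\|F(t\mathcal L)\|_{1\to1}\lesssim\|F\|_{L^\infty_s}$ for all $F$ supported in $[1/2,2]$, where $L^\infty_s$ is the $L^\infty$ Sobolev space.

For the Euclidean Laplacian, $\varsigma=d/2$ and $\alpha_p=(d-1)|1/p-1/2|$ [Mi, Pe]. The wave estimate extends to elliptic operators on compact manifolds [SSS]. For homogeneous sub-Laplacians one has
$$\alpha_1\le\varsigma\le\alpha_1+1/2\tag{1.1}$$
(see [MM2, §1.1]). In the Euclidean case the second inequality is an equality: the wave propagator is half a derivative better than a general multiplier oscillating at the same rate.

The Euclidean values are lower bounds for sub-Laplacians [MMN], and a central question is when they are attained. The equality $\varsigma=d/2$ was first found on Heisenberg groups [He, MSt1] and is now known in many other cases. The Euclidean wave exponent is known on Heisenberg, H-type and Métivier groups [MSt2, MSe, MM2]. In the setting of Carnot groups, Martini and Müller [MM2] put forward the conjecture that $\alpha_1=(d-1)/2$ whenever $\varsigma=d/2$.

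We consider the Grushin operators
$$\mathcal L=-\Delta_x-V(x)\Delta_y\quad\text{on }\mathbb R^{d_1}\times\mathbb R^{d_2},\qquad d=d_1+d_2 .$$
Their multipliers were studied for particular potentials in [MS, MM1, CS]. Dall'Ara and Martini [DM1] obtained a theorem that allows arbitrary step and is stable under perturbation, for $V$ a sum of functions of one variable. They asked what happens for genuinely multidimensional potentials. In the plane they later proved $\varsigma=d/2$ for a wide class of $V$ [DM2]. For waves, Meyer [Me] obtained the Euclidean exponent for $-\partial_x^2-x^2\partial_y^2$ with data in a strip, and higher-dimensional estimates are in [JT].

Call $V$ a *positive form of degree $2k$* if it is a homogeneous polynomial of degree $2k$ and $V(x)>0$ for $x\neq0$. Our main result shows that multidimensional potentials can destroy the entire half derivative in (1.1).

**Theorem 1.1.** *There is $k_0$ such that the following hold for all $k\ge k_0$ and $d_2\ge1$.*

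*(i) For every $d_1\ge2$ there is a convex positive form $V$ of degree $2k$ on $\mathbb R^{d_1}$ such that $\varsigma(\mathcal L)=d/2$ and*
$$\alpha_p(\mathcal L)=d\,\Big|\frac1p-\frac12\Big|\qquad\text{for all }p\in[1,\infty].$$

*(ii) If $d_1=2$, the forms with these properties are residual in a nonempty open subset of the space of forms of degree $2k$.*

The cause is dynamical. Let $V_0$ be a positive form on $\mathbb R^2$ and $H_0=|\xi|^2+V_0(x)$. A *horseshoe* of $V_0$ is an infinite, totally disconnected, transitive, locally maximal hyperbolic set of a Poincaré map of the Hamiltonian flow on $\{H_0=1\}$. Its Hausdorff dimension lies between $0$ and $2$.

**Theorem 1.2.** *(i) For every positive form $V$ we have $\varsigma(\mathcal L)\le d/2$ and $\alpha_p(\mathcal L)\le d|1/p-1/2|$.*

*(ii) Suppose that $d_1\geq 2$ and*
$$V(x)=V_0(x_1,x_2)+\sum_{j=3}^{d_1}x_j^{2k},\tag{1.2}$$
*where $V_0$ is a positive form of degree $2k$ with a horseshoe of dimension $2\delta$. Then, for $1\le p<2$,*
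$$\alpha_p(\mathcal L)=\alpha_{p'}(\mathcal L)\ge(d-1)\Big(\frac1p-\frac12\Big)+\frac{1}{2-\delta}\Big(\frac\delta p-\frac12\Big).$$

We add some comments.

1. A positive form in two variables is a sum of two squares of forms. The operators in Theorem 1.1 are therefore homogeneous Hörmander sums of squares, with polynomial coefficients and step $k+1$. The smallest examples live on $\mathbb R^3$.
2. For these operators the *first* inequality in (1.1) is an equality. The analogue for Grushin operators of the conjecture in [MM2] thus fails by the largest possible amount. In particular, their sharp multiplier theorem cannot be obtained by subordination from fixed-time wave estimates.
3. The Euclidean estimate fails for $p<2\delta$. Horseshoes persist under perturbation and their dimension varies continuously, so this failure is stable under perturbation of $V_0$.
4. The potentials of [DM1] have integrable flows and hence no horseshoes. Dropping decomposability leaves the multiplier threshold of a positive form unchanged, but it opens the way to a new obstruction for waves.

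### 1.2. Main ingredients of the proof and ties with quantum chaos

By homogeneity we may study waves of frequency $N$ at a time $T\simeq\log N$. The Euclidean gain of half a derivative expresses the fact that a wave issued from a point is confined to a shell of thickness $1/N$. Near a horseshoe the shell is stretched by a factor $J$, exponentially large in $T$, and folded into about $J^\delta$ sheets. Each sheet carries a fraction $1/J$ of the $L^2$ mass. If $\delta$ is close to $1$ and $J$ is close to $N$, the sheets almost fill an open set and the gain disappears.

Three things are needed to turn this picture into a proof.

1. We must compute the wave on each sheet for $J$ almost as large as $N$, well beyond the Ehrenfest range $J\le N^{1/2}$. Long-time WKB expansions of this kind go back to Anantharaman and Nonnenmacher [AN] and to Nonnenmacher and Zworski [NZ], where the value $\delta=1/2$ also plays a critical role. Our system is closed, so we must also show that waves which leave the horseshoe and come back do not interfere. We do this by an anisotropic localisation in the spirit of [DZ].
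2. We must show that the sheets do not pile up. This is an $L^2$ argument of the type introduced by Córdoba [Co].
3. We need polynomials with horseshoes of dimension close to $2$. We create a homoclinic tangency in a billiard near an ellipse (compare [DR, Do]) and transfer it to steep potentials (compare [TR]). We then apply Gorodetski's theorem [Go] on the conservative Newhouse phenomenon.

### 1.3. Open questions

We do not compute $k_0$, and the forms in Theorem 1.1 come from a Baire argument. Does the theorem hold for every $k\ge2$, and is its conclusion generic among all positive forms? We do not know the exact value of $\alpha_p$ when the horseshoes have dimension bounded away from $2$. The behaviour at the critical exponent is also left open.

### 1.4. Structure of the paper

Section 2 contains the semiclassical analysis along one orbit. Section 3 extracts from a horseshoe a large, well-separated family of orbits. Section 4 constructs the potentials, using a lemma proved in the Appendix. Theorems 1.1 and 1.2 are proved in Section 5.

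### 1.5. Notation

The symbols $\lesssim$ and $\simeq$ hide constants that depend only on fixed data, such as $V$, the horseshoe, cutoffs and exponents. The letter $N$ denotes a large parameter. We write $A\lessapprox B$ or $A=\tilde O(B)$ if $|A|\le C(\log N)^CB$. A quantity is *negligible* if it is $O(N^{-l})$ for every $l$; for functions and operators this refers to the $L^2$ norm. The *vertical* subspace of $T(T^*\mathbb R^n)$ is $\{dx=0\}$, and the *horizontal* subspace is $\{d\xi=0\}$.

## 2. A point source beyond the Ehrenfest time

Let $V$ be a positive form on $\mathbb R^n$, let $q=(|\xi|^2+V(x))^{1/2}$, and let $\Phi_t$ be the Hamiltonian flow of $q$. Fix $q_0>0$, a point $x'$, and $\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $[q_0/2,2q_0]$. For $1/2\le Nh\le2$ put $P=-h^2\Delta+V$ and
$$u_{T,h}=e^{-iT\sqrt P/h}\,\chi\big(\sqrt P/(Nh)\big)\,\delta_{x'} .$$

Consider an orbit $\gamma(t)=(x(t),\xi(t))$, $0\le t\le T$, with $x(0)=x'$, $q(\gamma)=q_0$ and $1\le T\lesssim\log N$. Write $\mathsf M_t=d\Phi_t(\gamma(0))$, and let $\ell$ be the vertical subspace at $\gamma(0)$.

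**Definition 2.1.** The orbit is *$J$-admissible* if there are numbers $J_t>0$ such that $J_0\simeq1$, $J_T\simeq J$, $J_s\lesssim J_t$ for $s\le t$, $J_s\simeq J_t$ for $|t-s|\le1$, and the following hold.

- (A1) $\|\mathsf M_t\mathsf M_s^{-1}\|\lessapprox J_t/J_s$ for $s\le t$.
- (A2) $|\mathsf M_sv|\lessapprox|\mathsf M_tv|$ for $s\le t$ and $v\in\ell$.
- (A3) $\mathsf M_T\ell$ is the graph $d\xi=B\,dx$ of a matrix with $\|B\|\lesssim1$, and $D:=|\det\partial x(T)/\partial\xi(0)|\lessapprox J$.

Fix a nonnegative function $a\in C_c^\infty(\{|x|<1\})$ with integral $1$. This section is devoted to the following result.

**Proposition 2.2.** *Let $0<\beta<1$, $0<\varepsilon<\beta/10$ and $r=N^{-\varepsilon}$. Let $\gamma$ be $J$-admissible with $J\le N^{1-\beta}$. There are a real function $\phi$ on $\{|x-x(T)|<r\}$ and a unimodular number $\omega$, both independent of $h$, with the following properties.*

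*(i) $\partial^\alpha\phi=\tilde O(1)$ for every $\alpha$, and $\phi(x(T))=-q_0^{-1}\int_0^TV(x(t))\,dt$.*

*(ii) If $z$ lies on the graph of $d\phi$, then $|\Phi_{t-T}(z)-\gamma(t)|\lessapprox r$ for $0\le t\le T$.*

*(iii) As $N\to\infty$, uniformly in $h$ and $\gamma$,*
$$\Big\langle u_{T,h},\ a\Big(\frac{x-x(T)}r\Big)e^{i\phi/h}\Big\rangle=\omega\,(2\pi h)^{-n/2}D^{-1/2}r^n\,(1+o(1)).$$

### 2.1. Moving frames

Because of the spectral cutoff, we may replace $\sqrt P$ in the exponential by a smooth compactly supported function of $P$. This is a semiclassical pseudodifferential operator whose Weyl symbol is $q+O(h^2)$ near $\{q=q_0\}$.

Divide $[0,T]$ into $m\simeq T$ equal steps of length at most $1$, with endpoints $t_j$. At time $t_j$ use affine symplectic coordinates centred at $\gamma(t_j)$ in which $\mathsf M_{t_j}\ell$ is horizontal. Their linear parts can be chosen in a fixed compact set. For $j=0$ we take the rotation exchanging $x$ and $\xi$, and for $j=m$ the shear $(x,\xi)\mapsto(x,\xi-Bx)$. We quantise these changes of coordinates by phase-space translations and metaplectic operators.

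The $j$th step of the flow becomes a symplectic map $\kappa_j$ with
$$\kappa_j(0)=0,\qquad d\kappa_j(0)=\begin{pmatrix}A_j&*\\0&A_j^{-T}\end{pmatrix},\qquad\|A_j^{\pm1}\|\lesssim1 .$$
The $j$th step of the propagator becomes a unitary operator $U_j$. By the standard theory [Zw, Chapters 10 and 11], microlocally near the origin,
$$U_jf(x)=(2\pi h)^{-n}\iint e^{i(S_j(x,\theta)-y\cdot\theta)/h}\,b_j(x,\theta;h)f(y)\,dy\,d\theta .$$
Here $S_j$ generates $\kappa_j$, the value $S_j(0,0)$ is the action $\int(\xi\cdot\dot x-q)\,dt$ of the step, and $b_j=\omega_j|\det\partial_x\partial_\theta S_j|^{1/2}+O(h)$ with $\omega_j$ a unimodular constant. All bounds are uniform, because the data range over a compact set.

Call $c$ an *amplitude* if it is supported in $\{|x|\lessapprox r\}$ and $\partial^\alpha c=\tilde O(r^{-|\alpha|})$. Suppose that all derivatives of a real function $\phi$ are $\tilde O(1)$, and that $d\phi$ and $D^2\phi$ are $o(1)$. Let $\phi'(x)$ be the critical value of
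$$(y,\theta)\mapsto S_j(x,\theta)-y\cdot\theta+\phi(y),\tag{2.1}$$
and let $G(x)$ be the $y$-component of the critical point. Then $\kappa_j$ maps the graph of $d\phi$ onto that of $d\phi'$. Stationary phase gives, up to a negligible error,
$$U_j(ce^{i\phi/h})=c'e^{i\phi'/h},\qquad c'=\omega_j|\det dG|^{1/2}\,c\circ G+\tilde O(hr^{-2}),\tag{2.2}$$
where $c'$ is an amplitude supported in $G^{-1}(\operatorname{supp}c)$. The analogous statement holds for $U_j^{-1}$.

From now on we write $J_j$ for $J_{t_j}$. With $A_{j,i}=A_{j-1}\cdots A_i$ and $A_{j,j}=I$, define the norms
$$|v|_j^2=\sum_{i\le j}|A_{j,i}^{-1}v|^2,\qquad\|\xi\|_j^2=\sum_{i\le j}(J_i/J_j)^2\,|A_{j,i}^T\xi|^2 .$$
By (A2) and (A1), $|v|\le|v|_j\lessapprox|v|$ and $|\xi|\le\|\xi\|_j\lessapprox|\xi|$. By construction,
$$|A_j^{-1}v|_j\le|v|_{j+1},\qquad\|A_j^T\xi\|_j\le(J_{j+1}/J_j)\,\|\xi\|_{j+1}.\tag{2.3}$$

### 2.2. Construction of the phase

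Choose $R$ with $r\le R\lessapprox r$ such that $|x|<r$ implies $|x|_m\le R$. Put $\mathcal D_j=\{|x|_j<(5-j/m)R\}$. Let $\phi_0=0$, and obtain $\phi_{j+1}$ and $G_j$ from $\phi_j|_{\mathcal D_j}$ by (2.1). The first two derivatives of each $\phi_j$ vanish at $0$. We claim that this construction can be carried out and that all derivatives of $\phi_j$ are $\tilde O(1)$.

Suppose that $D^3\phi_j=\tilde O(1)$ on $\mathcal D_j$. Then $D^2\phi_j=\tilde O(r)$, so
$$dG_j=A_j^{-1}+\tilde O(r).$$
By (2.3), $dG_j$ has norm at most $1+\tilde O(r)$ from $|\cdot|_{j+1}$ to $|\cdot|_j$. Since $r$ is smaller than every negative power of $\log N$, the domain of $\phi_{j+1}$ contains $\mathcal D_{j+1}$, and $G_j(\mathcal D_{j+1})\subset\mathcal D_j$.

Differentiating the critical value gives, for $l\ge3$,
$$D^l\phi_{j+1}=(D^l\phi_j\circ G_j)(dG_j,\dots,dG_j)+E_l,$$
where $E_l$ is bounded by a polynomial in the derivatives of $\phi_j$ of orders $2,\dots,l-1$. In particular $E_3=O(1)$. In the norms $|\cdot|_j$ we get
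$$\|D^3\phi_{j+1}\|\le(1+\tilde O(r))\|D^3\phi_j\|+O(1).$$
Thus $\|D^3\phi_j\|\lesssim m$, which closes the induction on $j$. Induction on $l$ then bounds the higher derivatives. In the same way, the chain rule shows that all derivatives of $G_i\circ\dots\circ G_{j-1}$ are $\tilde O(1)$.

Let $\phi$ be $\phi_m$ expressed in the original coordinates. Since $\xi\cdot\dot x-q=-V/q$, parts (i) and (ii) follow. We extend each $\phi_j$ arbitrarily, as a real function, to $\mathbb R^n$.

### 2.3. Backward localisation

Let $g_m=a(x/r)e^{i\phi_m/h}$ and $g_j=U_j^{-1}g_{j+1}$. This is the exact backward evolution of the test function. We show that it never leaves a small neighbourhood of $\gamma$.

Let $\mathcal B_j=\{|x|_j\le(2-j/m)R\}$. Choose amplitudes $0\le\chi_j\le1$ equal to $1$ on $\mathcal B_j$ and supported in $\{|x|_j\le(2-(j-\frac12)/m)R\}$. Put
$$\nu_j=N^{3\varepsilon-1}(1+1/m)^{m-j}J_m/J_j,\qquad\text{so that}\qquad N^{3\varepsilon-1}\lesssim\nu_j\lesssim r^2 .$$
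Let $\Pi_j$ be the orthogonal projection onto the functions whose semiclassical Fourier transform is supported in $\{\|\xi\|_j\le\nu_j\}$.

**Lemma 2.3.** *Let $W_j=e^{-i\phi_j/h}\,U_j^{-1}e^{i\phi_{j+1}/h}\chi_{j+1}\Pi_{j+1}$. Then $\mathbf 1_{\mathbb R^n\setminus\mathcal B_j}W_j$ and $(1-\Pi_j)W_j$ are negligible.*

*Proof.* Superposing plane waves costs only a fixed power of $N$. It therefore suffices to treat $e^{ix\cdot\theta/h}$ with $\|\theta\|_{j+1}\le\nu_{j+1}$. By (2.2) for $U_j^{-1}$, up to a negligible error,
$$U_j^{-1}\big(\chi_{j+1}e^{i(\phi_{j+1}+x\cdot\theta)/h}\big)=c_\theta\,e^{i\Psi(x,\theta)/h}.$$
Here all derivatives of $\Psi$ are $\tilde O(1)$, $\Psi(x,0)=\phi_j(x)$, and $\partial_\theta\Psi(x,0)=G_j^{-1}(x)$.

The amplitude $c_\theta$ is supported within $\tilde O(|\theta|)=\tilde O(r^2)$ of $G_j(\operatorname{supp}\chi_{j+1})$, hence in $\mathcal B_j$. This proves the first assertion.

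Next,
$$d_x(\Psi-\phi_j)=A_j^T\theta+\tilde O(r|\theta|),$$
and the higher $x$-derivatives of $\Psi-\phi_j$ are $\tilde O(|\theta|)$. By (2.3),
$$\|d_x(\Psi-\phi_j)\|_j\le\frac{1+\tilde O(r)}{1+1/m}\,\nu_j .$$
If $\|\xi\|_j>\nu_j$, the $x$-gradient of $\Psi-\phi_j-x\cdot\xi$ therefore has size $\gtrapprox|\xi|\gtrapprox\nu_j$. Each integration by parts in the Fourier transform of $c_\theta e^{i(\Psi-\phi_j)/h}$ gains a factor $\tilde O(h/(r|\xi|))$, which is $\tilde O(N^{-2\varepsilon})$. This proves the second assertion. ∎

The function $a(x/r)$ is supported in $\mathcal B_m$, and $(1-\Pi_m)a(x/r)$ is negligible. The $W_j$ are contractions, so errors add. By Lemma 2.3 and downward induction,
$$e^{-i\phi_j/h}g_j=W_j\cdots W_{m-1}\,a(\cdot/r)$$
up to a negligible error. Hence $g_j$ is negligible outside $\mathcal B_j$, and $(1-\Pi_0)g_0$ is negligible.

### 2.4. Proof of Proposition 2.2(iii)

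Define $c_0=1$ and $c_{j+1}=\omega_j|\det dG_j|^{1/2}c_j\circ G_j$, and put $f_j=c_je^{i\phi_j/h}$. By (A2) and §2.2, $c_j$ and its derivatives are $\tilde O(1)$. Since $D=\prod_j|\det A_j|$,
$$c_m=\Big(\prod_j\omega_j\Big)D^{-1/2}(1+\tilde O(r)).$$

Apply (2.2) to $\chi_jf_j$. Both $\chi_j\circ G_j$ and $\chi_{j+1}$ equal $1$ on $\mathcal B_{j+1}$, and $g_{j+1}$ is negligible outside this set. As $\|g_j\|_2\simeq r^{n/2}$, we get
$$\langle\chi_jf_j,g_j\rangle=\langle U_j(\chi_jf_j),g_{j+1}\rangle=\langle\chi_{j+1}f_{j+1},g_{j+1}\rangle+\tilde O(hr^{n-2}).$$
Summing over $j$,
$$\langle\chi_0,g_0\rangle=\Big(\prod_j\omega_j\Big)D^{-1/2}r^n(1+\tilde O(r))+\tilde O(hr^{n-2}).$$
The last error is of lower order, because $D^{-1/2}\gtrapprox N^{-1/2}$.

Finally, $\chi(\sqrt P/(Nh))\delta_{x'}$ has $L^2$ norm $O(N^{n/2})$ and agrees with $\delta_{x'}$ microlocally near $\gamma(0)$. In the frame $j=0$, the distribution $\delta_{x'}$ is a constant of modulus $(2\pi h)^{-n/2}$ whose argument does not depend on $h$. Since $g_0$ is microlocalised at the origin, part (iii) follows. ∎

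## 3. Orbits that follow a horseshoe

Let $V$ be as in Theorem 1.2(ii) and $n=d_1$. Put $H_j=\xi_j^2+x_j^{2k}$ for $3\le j\le n$, so that $q^2=H_0+\sum_jH_j$. We work on the compact invariant set $\mathcal S$ where $H_0$ and all the $H_j$ equal $1$. There $q=q_0=\sqrt{n-1}$. The components of an orbit of $\Phi_t$ are orbits of $H_0,H_3,\dots,H_n$, run at constant speed.

**Proposition 3.1.** *Let $\vartheta>1$, and let $\varepsilon>0$ be small in terms of $\vartheta$. There are a point $x'\ne0$ and arbitrarily large numbers $J$ for which the following holds with $N=J^\vartheta$. There are a time $T\simeq\log N$ and $J$-admissible orbits $\gamma_1,\dots,\gamma_M$ on $[0,T]$, starting over $x'$, with $M\gtrapprox J^\delta$. Their phases $\phi_i$, given by Proposition 2.2, satisfy $-\phi_i\simeq T$ and*
$$|d\phi_i(x)-d\phi_{i'}(x)|\gtrsim|i-i'|/J\tag{3.1}$$
*wherever both are defined.*

We use a classical fact about conjugate points. If the $\xi$-Hessian of a Hamiltonian is positive definite along an orbit segment, then a Lagrangian subspace transported by the flow is transverse to the vertical except at isolated times. This applies to $H_0$ everywhere, and to $q$ where $x\neq0$.

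### 3.1. The horseshoe

Let $f$ be the Poincaré map, which preserves area, and let $\Lambda$ be the horseshoe. We recall some standard facts; see [PT, Chapter 4 and Appendix 2] and [McM].

There is a finite Markov family of disjoint small rectangles, with invariant cone fields, that contains $\Lambda$ in its interior. Fix one of them, $\mathcal R$, and draw it with the unstable direction horizontal. Let $w$ be an allowed itinerary of length $m$ from $\mathcal R$ to $\mathcal R$. The points that follow $w$ form a vertical strip $\mathcal R_w$. Its image $\mathcal R^w=f^m(\mathcal R_w)$ is a horizontal strip bounded by uniformly Lipschitz graphs, and these strips are disjoint.

By bounded distortion, $f^m$ expands the unstable cone over $\mathcal R_w$ by a factor comparable to a single number $J_w$, with $\log J_w\simeq m$. By preservation of area, $\mathcal R^w$ has height $\simeq1/J_w$ everywhere.

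Preservation of area also implies that the stable and unstable dimensions of $\Lambda$ both equal $\delta$. The dimension formula then gives
$$\sum_wJ_w^{-\delta}\simeq1\tag{3.2}$$
for infinitely many $m$. We consider only such $m$.

### 3.2. Choice of the orbits

Take a periodic orbit through $\Lambda\cap\mathcal R$. Choose a point $(\bar x,\bar\xi)$ on it, with $\bar x\ne0$ and $\bar\xi\neq0$, at which the weak stable plane is transverse to the vertical. This is possible because that plane is Lagrangian.

The circle $C=\{x=\bar x\}\cap\{H_0=1\}$ is then transverse at $(\bar x,\bar\xi)$ to the weak stable manifold, within the energy surface. By the inclination lemma, the flow carries an arc of $C$ in bounded time to a horizontal curve that crosses $\mathcal R$ close to the unstable manifold of the periodic point.

For each $w$, choose a point of this arc whose image lies in $\mathcal R_w$ and on a local stable manifold of $\Lambda$. Its subsequent returns stay at a distance $\gtrsim1$ from the boundaries of the rectangles. Complete this point by $x_j=0$, $\xi_j=1$ for $j\ge3$. This defines an orbit $\gamma_w$ in $\mathcal S$ that starts over $x'=(\bar x,0)$. Let $t_w\simeq m$ be the time at which it arrives in $\mathcal R^w$.

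Fix a small $c>0$. By (3.2) and the pigeonhole principle, there are $J$ and $T_0$ such that $\gtrsim J^\delta/m^2$ itineraries satisfy
$$J\le J_w\le2J,\qquad T_0\le t_w\le T_0+c .$$

For every point of $\mathcal S$ and every Lagrangian subspace at that point, some time in $[0,c]$ carries the subspace to one transverse to the vertical. By compactness, finitely many times suffice, with uniform transversality. After discarding all but a fixed proportion of the itineraries, we therefore find a common $T\in[T_0,T_0+c]$ for which the first half of (A3) holds.

### 3.3. Admissibility

Let $X_j$ be the Hamiltonian vector field of $H_j$, for $j\in\{0,3,\dots,n\}$. Let $Z_j$ be the scaling field $x\cdot\partial_x+k\,\xi\cdot\partial_\xi$ in the corresponding variables. By homogeneity, the bundle $E^c$ spanned by all the $X_j$ and $Z_j$ is invariant. On it, $d\Phi_t$ and its inverse have norm $O(1+|t|)$.

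Since $Z_jH_j=2kH_j\ne0$, the bundle $E^c$ is symplectic. Its symplectic complement $Q$ is an invariant plane bundle, tangent to $\{H_0=1\}$ in the first two degrees of freedom. On $Q$, the linearised flow is that of the Poincaré map, up to bounded identifications.

Let $v_0\in\ell$ be a unit tangent vector to $C$ at $\gamma_w(0)$. Write $v_0=e^u+bX_0$ with $e^u\in Q$. Let $e^s\in Q$ be a unit stable vector, and put $J_t=|\mathsf M_te^u|$. By the cone conditions, $J_t$ has the properties required in Definition 2.1, $|\mathsf M_te^s|\simeq1/J_t$, and the angle between $\mathsf M_te^u$ and $\mathsf M_te^s$ is bounded below. This proves (A1).

Now let $v=v^ue^u+v^se^s+v^c\in\ell$, with $v^c\in E^c$. Since $\ell$ is Lagrangian, $v$ is symplectically orthogonal to $v_0$. This forces $|v^s|\lesssim|v^c|$. Consequently
$$|\mathsf M_tv|\lessapprox J_t|v^u|+|v^c|\lessapprox|\mathsf M_tv|,$$
which proves (A2). It also shows that $\mathsf M_T$ has norm $\tilde O(1)$ on the hyperplane $\{v^u=0\}$ of $\ell$. Hence $D\lessapprox J$, and (A3) holds.

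### 3.4. Separation

No orbit in $\mathcal S$ stays in $\{x=0\}$ for a unit of time. By compactness, $\int_0^TV(x(t))\,dt\simeq T$. Proposition 2.2(i) now gives $-\phi_w\simeq T$.

Define a map $\pi$ as follows: take the first two degrees of freedom, rescale to $\{H_0=1\}$, and flow for a short time to the section. For $c$ small, $\pi$ is uniformly Lipschitz on a neighbourhood of all the points $\gamma_w(T)$.

Scaling sends orbits to orbits. By Proposition 2.2(ii), the backward orbit of any point on the graph of $d\phi_w$ therefore has itinerary $w$ after rescaling. Thus $\pi$ maps this graph into $\mathcal R^w$.

Order the selected strips from bottom to top, keep every second one, and number them $1,\dots,M$. Between the $i$th and the $i'$th there are at least $|i-i'|$ strips of height $\gtrsim1/J$. Their distance is therefore $\gtrsim|i-i'|/J$. Since $\pi$ is Lipschitz, (3.1) follows, and Proposition 3.1 is proved. ∎

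## 4. Polynomial potentials with large horseshoes

The aim of this section is the following statement.

**Proposition 4.1.** *For every sufficiently large $k$ there is a nonempty open set $\mathcal U$ of convex positive forms of degree $2k$ on $\mathbb R^2$ such that each form in a residual subset of $\mathcal U$ has horseshoes of dimension arbitrarily close to $2$.*

We rely on Gorodetski's theorem on conservative homoclinic bifurcations.

**Theorem 4.2** ([Go]). *Let $f_\mu$ be a smooth family of area-preserving $C^\infty$ surface diffeomorphisms. Suppose that a hyperbolic fixed point of $f_0$ has a quadratic homoclinic tangency that unfolds generically, that is, with nonzero speed. Then there is a nonempty open set of parameters, arbitrarily near $0$, with the following property. For $\mu$ in a residual subset of it, the homoclinic class of the fixed point contains horseshoes of Hausdorff dimension arbitrarily close to $2$.*

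### 4.1. A billiard with a tangency

Consider the billiard in a noncircular ellipse centred at the origin, with foci $F_\pm$. We identify states under $x\mapsto-x$. The major axis becomes a hyperbolic fixed point. Its stable and unstable manifolds coincide, and they consist of the orbits passing alternately through the two foci.

If $z_j$ are the reflection points of such an orbit, then the points $(-1)^jz_j$ move strictly monotonically along one half of the ellipse. So if $I$ is a sufficiently short arc away from the vertices, each of these orbits meets $I\cup(-I)$ at most once.

Let $\theta$ be the angular elliptic coordinate, shifted to vanish at the centre of $I$. Modify the boundary on $I$, and symmetrically on $-I$, to the curve $z_\mu(\theta)$ determined by
$$|z_\mu(\theta)-F_+|+|z_\mu(\theta)-F_-|=\text{const}+\tau\,\zeta(\theta)(\theta^3-\mu\theta),\qquad|\mu|\le1 .$$
Here the constant is the length of the major axis, and $\zeta$ is a cutoff supported in $I$ and equal to $1$ near $0$. For small fixed $\tau>0$, the new boundary is smooth and has positive curvature.

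Use the Birkhoff coordinates $(\theta,p_\theta)$. Rays that reach $I$ from $F_+$ still lie on the unstable manifold, because their past does not meet the perturbation. They form the curve
$$p_\theta=\partial_\theta|z_\mu(\theta)-F_+| .$$
Likewise, rays that leave $I$ towards $F_-$ lie on the stable manifold, and they form the curve
$$p_\theta=-\partial_\theta|z_\mu(\theta)-F_-| .$$
Near $\theta=0$ the difference of these two functions is exactly $\tau(3\theta^2-\mu)$. There is thus a quadratic homoclinic tangency at $\mu=0$, and it unfolds with nonzero speed.

### 4.2. From billiards to forms

Let $g_\mu$ be the norm whose unit ball is the table. Let $y_\mu(\sigma)$ be a smooth regular parametrisation of the boundary of the polar body, so that $g_\mu(x)=\max_\sigma x\cdot y_\mu(\sigma)$. Define
$$V_{k,\mu}(x)=k^{1/2}\oint\big(x\cdot y_\mu(\sigma)\big)^{2k}\,d\sigma .$$
This is a positive form of degree $2k$, and its Hessian is positive definite off the origin.

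The polar curve has positive curvature, so the two maxima of the integrand are nondegenerate. By Laplace's method, $V_{k,\mu}/g_\mu^{2k}$ converges to a positive function, in $C^\infty$ on the unit circle and jointly in $\mu$. Therefore
$$\psi_k:=\frac1{2k}\log V_{k,\mu}\ \longrightarrow\ \log g_\mu\quad\text{in }C^\infty_{\rm loc}\big((\mathbb R^2\setminus\{0\})\times[-1,1]\big).\tag{4.1}$$

**Lemma 4.3.** *On any compact set of nongrazing billiard states, the flow of $|\xi|^2+V_{k,\mu}$ at energy $1$ has, for large $k$, an exact area-preserving Poincaré map. As $k\to\infty$, this map converges to the billiard map in $C^\infty$, jointly in $\mu$.*

The lemma is a form of the approximation theorem of Turaev and Rom-Kedar [TR]. A proof is given in the Appendix.

### 4.3. Proof of Proposition 4.1

A quadratic tangency with nonzero unfolding speed persists under $C^3$-small changes of the family. For every large $k$, the Poincaré maps of $V_{k,\mu}$, taken modulo $x\mapsto-x$, therefore have such a tangency at some $\mu_k$.

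The speed depends only on the first derivative of the family. So we may replace the curve $\mu\mapsto V_{k,\mu}$ by its tangent line at $\mu_k$. By persistence, all nearby parallel lines also carry such a tangency. Parametrise these lines by $b$ in a ball $\mathcal O$ of a complementary subspace.

The Poincaré maps are defined only on part of the annulus, but this is harmless. If $\tau$ is small and $k$ is large, Moser's twist theorem gives invariant circles on both sides of the separatrices. These circles enclose the homoclinic class. Outside them we can patch the generating function with that of an integrable map and obtain global diffeomorphisms. Theorem 4.2 thus applies on each line, and the resulting horseshoes belong to the actual flow. Lifting through the symmetry $x\mapsto-x$ preserves their dimension.

Let $\mathcal G$ be the set of positive forms that have horseshoes of dimension arbitrarily close to $2$. It is a $G_\delta$ set, because horseshoes persist and their dimension is continuous [McM].

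For each $b\in\mathcal O$ there is an open interval $I$ with rational endpoints such that $\{b\}\times I\subset\overline{\mathcal G}$. For fixed $I$, the set of such $b$ is closed. By Baire's theorem, one of these sets has an interior point. Hence $\overline{\mathcal G}$ contains a nonempty open set $\mathcal U$, and $\mathcal G$ is residual in $\mathcal U$. We may take $\mathcal U$ as close to $V_{k,\mu_k}$ as we wish, so that its elements are convex. ∎

## 5. Analysis of Grushin operators and proof of the theorems

### 5.1. Preliminaries

Let $V$ be a positive form of degree $2k$. The operator $\mathcal L$ is homogeneous of degree $2$ under the dilations $(x,y)\mapsto(tx,t^{k+1}y)$. By [RS] (see also [DM1, §5.1]), it satisfies Gaussian heat kernel bounds for a distance $\varrho\gtrsim|x-x'|$. The ball of radius $t$ about $z'=(x',y')$ has volume
$$\mathcal V(z',t)\simeq t^d\max\{t,|x'|\}^{kd_2}.$$

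These bounds have a standard consequence [DOS]. There is $l_0$ such that, for $F$ supported in a fixed compact subset of $(0,\infty)$, for $1\le p\le2$ and for $l\in\mathbb N$,
$$\big\|(1+R\varrho(\cdot,z'))^l\,\mathcal K_{F(\mathcal L/R^2)}(\cdot,z')\big\|_p\lesssim\mathcal V(z',1/R)^{-1/p'}\|F\|_{C^{l+l_0}}.\tag{5.1}$$
Here $\mathcal K$ denotes the integral kernel. When $p=2$ and $l=0$, the last norm can be replaced by $\|F\|_\infty$.

We always take $y'=0$. With $A_\rho=-\Delta+\rho^2V$, the partial Fourier transform in $y$ gives
$$\mathcal K_{F(\mathcal L)}((x,y),z')=(2\pi)^{-d_2}\int e^{i\eta\cdot y}\,[F(A_{|\eta|})\delta_{x'}](x)\,d\eta .\tag{5.2}$$

### 5.2. Proof of Theorem 1.2(i)

As in [MM1, DM2], we localise in $y$ by differentiating in $\eta$.

**Proposition 5.1.** *Let $\lambda\ge2$, and let $F$ be supported in $[1/4,4]$ with $|F^{(l)}|\le C_l\lambda^l$ for all $l$. Then $\|F(\mathcal L)\|_{1\to1}\lesssim_\varepsilon\lambda^{d/2+\varepsilon}$ for every $\varepsilon>0$.*

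*Proof.* For $j\in\mathbb Z$, let $\mathcal H^j$ be the space with norm $\|(1+A_\rho)^jf\|_2$. The global elliptic estimates for $A_1$ [Gr], together with scaling, give
$$\|A_\rho^j(\rho^2Vf)\|_2\lesssim\|A_\rho^{j+1}f\|_2\qquad(j\ge0).$$
By this and duality, multiplication by $\rho^2V$ maps $\mathcal H^{j+1}$ to $\mathcal H^j$ for all $j\in\mathbb Z$, uniformly in $\rho$. Since the heat kernel of $A_\rho$ is dominated by the free one, $\delta_{x'}$ is uniformly bounded in $\mathcal H^{-j}$ for $j>d_1/4$.

Put $\kappa_\rho=F(A_\rho)\delta_{x'}$. It vanishes for $\rho\ge C$, because $A_\rho\gtrsim\rho^{2/(k+1)}$. We claim that
$$\|(1+\rho^2V)\kappa_\rho\|_2\lesssim1,\qquad\|(1+\rho^2V)(\rho\partial_\rho)^l\kappa_\rho\|_2\lesssim\lambda^{l+1}.\tag{5.3}$$
The first bound is immediate. For the second, take $j$ large, put $F_j(E)=(1+E)^jF(E)$, and write
$$F(A_\rho)=\frac1{2\pi}\int\widehat{F_j}(s)\,e^{isA_\rho}(1+A_\rho)^{-j}\,ds .$$
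We have $\rho\partial_\rho A_\rho=2\rho^2V$. By Duhamel's formula and the resolvent identity, each derivative $\rho\partial_\rho$ costs at most one step in the scale $\mathcal H^j$ and one factor $1+|s|$. Since $\int|\widehat{F_j}(s)|(1+|s|)^l\,ds\lesssim\lambda^{l+1}$, the claim follows.

Let $K=\mathcal K_{F(\mathcal L)}(\cdot,z')$ and $\Lambda=\lambda^{1+\varepsilon}$. By (5.1) with $l$ large, $K$ has $L^1$ norm $O(1)$ outside the ball $\mathcal B$ of radius $\Lambda$ about $z'$. Put $\rho_0=\max\{\Lambda,|x'|\}^{-k}$. Use smooth cutoffs in (5.2) to write $K=\sum_{j\ge0}K_j$, where $|\eta|\lesssim\rho_0$ in $K_0$, and $|\eta|\simeq\rho_j:=2^j\rho_0$ in $K_j$ for $j\geq 1$.

By Plancherel's theorem and (5.3),
$$\|K_0\|_{L^1(\mathcal B)}\lesssim|\mathcal B|^{1/2}\rho_0^{d_2/2}\lesssim\Lambda^{d/2}.$$
For $j\ge1$, in the same way,
$$\|(1+\rho_j^2V)K_j\|_2\lesssim\rho_j^{d_2/2},\qquad\big\|(1+\rho_j^2V)\,|\rho_jy|^{2l}K_j\big\|_2\lesssim\rho_j^{d_2/2}\lambda^{2l+1}.$$
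Apply the Cauchy–Schwarz inequality on $\{|x-x'|\lesssim\Lambda\}$. Use the first bound where $|\rho_jy|\le\Lambda$, and the second, with $l$ large, elsewhere. This gives
$$\|(1+\rho_j^2V)K_j\|_{L^1(\mathcal B)}\lesssim\Lambda^{d/2}.$$

If $|x'|\le C\Lambda$, only $O(\log\lambda)$ of the $K_j$ are nonzero. If $|x'|>C\Lambda$ with $C$ large, then $\rho_j^2V\simeq4^j$ on $\mathcal B$ and the series converges. In both cases $\|K\|_1\lesssim\Lambda^{d/2}\log\lambda$. Since $\varepsilon$ is arbitrary, the proposition follows. ∎

A function in $L^\infty_s$ supported in $[1/2,2]$ is a sum of functions supported in $[1/4,4]$, the $j$th of which has $l$th derivative $O(2^{j(l-s)})$. Proposition 5.1 and homogeneity therefore give $\varsigma(\mathcal L)\le d/2$.

Likewise, the dyadic piece of $e^{i\sqrt{\mathcal L}}$ with $\sqrt{\mathcal L}\simeq\lambda\ge2$ has norm $O(\lambda^{d/2+\varepsilon})$ on $L^1$ and $O(1)$ on $L^2$. Interpolation, duality and summation control the high frequencies when $\alpha>d|1/p-1/2|$. The low-frequency part of $(1+\mathcal L)^{-\alpha/2}e^{i\sqrt{\mathcal L}}-e^{-\mathcal L}$ is a sum of dyadic pieces with geometrically decaying norms, by (5.1). This proves Theorem 1.2(i). ∎

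### 5.3. Proof of Theorem 1.2(ii)

Duality gives $\alpha_p=\alpha_{p'}$. Let $1\le p<2$, and suppose that $(1+\mathcal L)^{-\alpha/2}e^{i\sqrt{\mathcal L}}$ is bounded on $L^p$. Fix $\vartheta>2-\delta$, and let $\varepsilon$ be small in terms of $\vartheta-(2-\delta)$. Take $x'$, $J$, $N=J^\vartheta$, $T$ and the orbits $\gamma_i$ from Proposition 3.1. Let $x_i$ be the final position of $\gamma_i$, and let $\phi_i$ and $\omega_i$ be given by Proposition 2.2.

Let $K$ be the kernel of $e^{-iT\sqrt{\mathcal L}}\chi(\sqrt{\mathcal L}/N)$ with source $z'=(x',0)$. By homogeneity and complex conjugation, $(1+T^2\mathcal L)^{-\alpha/2}e^{-iT\sqrt{\mathcal L}}$ is bounded on $L^p$ uniformly in $T$. Since $x'\neq0$, we have $\mathcal V(z',1/N)\simeq N^{-d}$. Hence (5.1) gives
$$\|K\|_p\lessapprox N^{\alpha+d/p'},\qquad\|K\|_2\lesssim N^{d/2}.\tag{5.4}$$

*The test function.* Choose a nonzero $\varphi\in C_c^\infty(1/2,2)$ with $\varphi\geq0$, and put
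$$G_i(x,y)=\omega_i\,a\Big(\frac{x-x_i}r\Big)\int e^{i(\eta\cdot y+|\eta|\phi_i(x))}\varphi(|\eta|/N)\,d\eta,\qquad G=\sum_{i=1}^MG_i .$$
For $h=1/|\eta|$ we have $A_{|\eta|}=h^{-2}P$. So by (5.2), the partial Fourier transform of $K$ is $u_{T,h}$. Plancherel's theorem, Proposition 2.2(iii) and (A3) yield
$$\operatorname{Re}\langle K,G\rangle\gtrapprox M\,J^{-1/2}N^{d_2+d_1/2}\,r^{d_1}.\tag{5.5}$$

Since $|\phi_i|\ge1$, the asymptotics of the Fourier transform of the sphere and integration by parts in $|\eta|$ give, for every $l$,
$$|G_i(x,y)|\lesssim N^{(d_2+1)/2}\big(1+N\big||y|+\phi_i(x)\big|\big)^{-l}.$$
Thus $G_i$ is negligible outside the sheet
$$\Sigma_i=\big\{(x,y):\ |x-x_i|<r,\ \big||y|+\phi_i(x)\big|\le N^{\varepsilon-1}\big\},\qquad|\Sigma_i|\lessapprox N^{\varepsilon-1}.$$

*Overlap of the sheets.* Let $i\ne i'$ and $\theta=|i-i'|/J$. The projection of $\Sigma_i\cap\Sigma_{i'}$ to the $x$-space lies in the set where $|\phi_i-\phi_{i'}|\le2N^{\varepsilon-1}$.

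On balls of radius $r=N^{-\varepsilon}$, we may replace the phases by Taylor polynomials of degree $O(1/\varepsilon)$, with $C^1$ error $O(N^{-5})$. By (3.1), the difference of these polynomials has gradient $\gtrsim\theta$ on the intersection of the balls. At each point, some partial derivative therefore has modulus $\gtrsim\theta$. Along a coordinate line, a polynomial of bounded degree has boundedly many intervals of monotonicity. So the projection has measure $\lesssim N^{\varepsilon-1}/\theta$, and
$$|\Sigma_i\cap\Sigma_{i'}|\lessapprox N^{2\varepsilon-2}\frac J{|i-i'|}.$$

Let $\mathfrak m=\sum_i\mathbf 1_{\Sigma_i}$. Since $\mathfrak m^2\le2\mathfrak m(\mathfrak m-1)$ where $\mathfrak m\ge2$, and $M\lesssim J$, we obtain
$$|\{\mathfrak m=1\}|\lessapprox MN^{\varepsilon-1},\qquad\int_{\{\mathfrak m\ge2\}}\mathfrak m^2\lessapprox MJN^{2\varepsilon-2}.\tag{5.6}$$

*Conclusion.* Up to a negligible error, $|G|\lesssim N^{(d_2+1)/2}\mathfrak m$. Estimate $\langle K,G\rangle$ by Hölder's inequality on $\{\mathfrak m=1\}$ and by the Cauchy–Schwarz inequality on $\{\mathfrak m\ge2\}$. Combining (5.4)–(5.6) and dividing by $N^{(d_2+1)/2}$, we find
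$$MJ^{-1/2}N^{(d-1)/2-d_1\varepsilon}\lessapprox N^{\alpha+d/p'}\big(MN^{\varepsilon-1}\big)^{1/p'}+(MJ)^{1/2}N^{d/2-1+\varepsilon}.$$

As $M\gtrapprox J^\delta$, the ratio of the last term to the left-hand side is
$$\lessapprox(J^{2-\delta}/N)^{1/2}N^{(d_1+1)\varepsilon}.$$
This is a negative power of $N$, by the choice of $\vartheta$ and $\varepsilon$. The last term can therefore be absorbed, and
$$N^{\alpha+(d_1+1)\varepsilon}\gtrapprox J^{\delta/p-1/2}\,N^{(d-1)(1/p-1/2)}.$$
Let $J\to\infty$, then $\varepsilon\to0$, and finally $\vartheta\downarrow2-\delta$. This gives the stated lower bound for $\alpha$. ∎

### 5.4. Proof of Theorem 1.1

Let $V_0$ belong to the residual set of Proposition 4.1, and define $V$ by (1.2). Then $V$ is a convex positive form. Letting $\delta\to1$ in Theorem 1.2(ii) gives $\alpha_p(\mathcal L)\ge d|1/p-1/2|$ for all $p$, and Theorem 1.2(i) gives the reverse inequality.

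The dyadic argument at the end of §5.2 shows that $\alpha_1\le\varsigma$. Hence $d/2=\alpha_1(\mathcal L)\le\varsigma(\mathcal L)\le d/2$. Both parts of the theorem follow. ∎

## Appendix. Proof of Lemma 4.3

Near the boundary of the table, use orthogonal coordinates $(\theta,\psi_k)$, where $\theta$ is constant along the gradient lines of $\psi_k$. Take as a section the part of the energy surface where the momentum conjugate to $\psi_k$ vanishes. On it the Liouville form is $p_\theta\,d\theta$, so the return map is exact and area-preserving in the coordinates $(\theta,p_\theta)$.

Put $s=2k\psi_k(x)$, so that $V_{k,\mu}=e^s$. On the section,
$$e^s=1-|\nabla\theta|^2p_\theta^2 .$$
On compact sets of nongrazing states, this equation determines $s$ as a bounded smooth function of $(\theta,p_\theta,\mu)$. By (4.1), these functions converge in $C^\infty$ as $k\to\infty$.

In the rescaled time $\sigma=2kt$, Hamilton's equations read
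$$\frac{dx}{d\sigma}=\frac\xi k,\qquad\frac{d\xi}{d\sigma}=-e^s\nabla\psi_k(x),\qquad\frac{ds}{d\sigma}=2\,\xi\cdot\nabla\psi_k(x).$$
Start from the section at $\sigma=0$. By (4.1), the solutions converge in $C^\infty$, on bounded $\sigma$-intervals, to those of the limiting system. In that system $x$ is a fixed boundary point, the tangential component of $\xi$ is constant, and the normal component reverses between $\sigma=-\infty$ and $\sigma=+\infty$. This is the law of reflection.

It remains to control the tails. We have
$$\frac{d^2s}{d\sigma^2}=-2e^s|\nabla\psi_k|^2+O(1/k).$$
Hence there are $c,c'>0$ such that $s\le C-c|\sigma|$ for $|\sigma|\le c'k$. The factor $e^s$ is thus integrable against any power of $\sigma$, uniformly in $k$. Apply Gronwall's inequality to the variational equations, one order at a time. On this interval, all derivatives of $(x,\xi)$ with respect to $(\theta,p_\theta,\mu)$ stay bounded, and those of $s$ are $O(1+|\sigma|)$.

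The pair $(\xi,x\wedge\xi)$ describes the oriented line of motion, and its $\sigma$-derivative contains the factor $e^s$. By dominated convergence, its values at $\sigma=\pm c'k$ converge in $C^\infty$ to the outgoing and incoming billiard lines.

Between two collisions the orbit stays in a compact subset of the interior of the table. There $V_{k,\mu}$ and all its derivatives are exponentially small in $k$, so the line of motion changes by an exponentially small amount in $C^\infty$. Composing the outgoing map with the inverse of the incoming map gives the return map, which therefore converges to the billiard map. ∎
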